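\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{K\"ahler geometry of the space of circle patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\I}{\mathbf{i}}
\newcommand{\St}{\widetilde S}
\newcommand{\Vt}{\widetilde V}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
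\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\theoremstyle{definition}
\newtheorem{defi}{Definition}

\begin{document}
\maketitle

\begin{abstract}
We study the space of Delaunay circle patterns with prescribed angles on the complex projective surfaces of genus $g\geq2$. Lam conjectured that Goldman's form is non-degenerate on this space. We prove that it is the K\"ahler form of a complete metric which dominates the Weil--Petersson metric, and that the space is symplectomorphic to $\R^{6g-6}$. The main tool is a Hermitian form attached to a triangulation decorated by flags. It decreases when a flag is erased.
\end{abstract}

\section{Introduction}

In \cite{La1}, Lam compared two closed 2-forms on the deformation space of a circle pattern. One is pulled back from Goldman's form on the $\mathrm{PSL}(2,\C)$-character variety of a closed surface, the other from the Weil--Petersson form of the surface punctured at the vertices of the pattern. He showed that they agree, and conjectured that they are non-degenerate \cite[Conjecture B]{La1}. Our purpose is to prove this conjecture and to identify the resulting symplectic manifold.

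We fix the following notation. The surface $S$ is closed and oriented, of genus $g\geq2$, with fundamental group $\Gamma$ and Teichm\"uller space $\cT$. The letter $\Theta$ stands for a cell decomposition of $S$ together with an angle $\theta_e\in(0,\pi)$ for each edge $e$. We denote by
\begin{itemize}
\item $P(\Theta)$ the space of marked complex projective structures on $S$ equipped with a Delaunay circle pattern of type $\Theta$ (see section \ref{patterns}), which we assume to be non-empty,
\item $F:P(\Theta)\to\cT$ the map which retains only the complex structure,
\item $\omega$ the pull-back to $P(\Theta)$ of Goldman's form, normalized as in \cite{La1} (see section \ref{summary}).
\end{itemize}

\begin{rem}
Lam triangulates the faces and gives the angle $0$ to the added diagonals. As in \cite{BS,SY}, we always require the edges of positive angle to cut $S$ into discs. Circle packings with a given nerve are a special case: together with its dual circles, a packing is a pattern with all angles equal to $\pi/2$.
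\end{rem}

Our main result is the following.

\begin{theo}\label{kahler}
The map $F$ is a local diffeomorphism, so that $P(\Theta)$ inherits a complex structure $J$ from $\cT$. The form $\omega$ is a K\"ahler form for $J$, and every tangent vector $w$ satisfies
$$\omega(w,Jw)\geq\|dF(w)\|^2_{WP}.$$
In particular, $\omega$ is non-degenerate at every point of $P(\Theta)$.
\end{theo}

The Weil--Petersson norm is normalized in (\ref{wp}). Note that the bound depends neither on the genus nor on $\Theta$. A more precise version of it leads to a global statement.

\begin{theo}\label{darboux}
The K\"ahler metric of theorem \ref{kahler} is complete. The manifold $(P(\Theta),\omega)$ is symplectomorphic to the standard $\R^{6g-6}$, and therefore to $\cT$ with its Weil--Petersson form.
\end{theo}

The formalism resembles that of March\'e and Will \cite{MW}, who adapted to $\mathrm{PU}(2,1)$ the coordinates of Fock and Goncharov \cite{FG}. They replace a representation by an equivariant family of flags at the vertices of a triangulation, and read everything from invariants of pairs and triples of flags. We do the same for first order deformations of flags of $\C^2$. Summing the invariants of the triangles gives a Hermitian form $H$. We then let the family of flags vary. Erasing a flag decreases $H$, and by passing to finite covers one can erase all but an arbitrarily small proportion of the flags. The motion of the remaining ones is negligible, and what is left of $H$ is computed by Stokes' formula.

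The spaces $P(\Theta)$ were introduced, for packings, by Kojima, Mizushima and Tan \cite{KMT}. Each contains exactly one Fuchsian structure, by a theorem of Bobenko and Springborn \cite{BS}. Schlenker and Yarmola proved that $F$ is proper \cite{SY}. Bonsante and Wolf \cite{BW} for packings, and Schlenker \cite{Sc2} for patterns, proved that $P(\Theta)$ is a manifold immersed in the space of projective structures. To our knowledge, the non-degeneracy of $\omega$ on all of $P(\Theta)$ was known only for tori \cite{La2}. Kojima, Mizushima and Tan predicted that $F$ is a homeomorphism. We pass through that statement in section \ref{infinity}, but it is not the object of this article, and it does not imply Lam's conjecture: Goldman's form vanishes identically on a Bers section, which also projects homeomorphically to $\cT$.

Several of our tools are classical. The invariant of a triangle is Penner's \cite{Pe}, and the sign in proposition \ref{four} is the one used by Choi \cite{Ch} for ideal triangulations of 3-manifolds. For points moving on the Riemann sphere, $H$ is the K\"ahler form of David and Eynard \cite{DE}. Its relation to the Weil--Petersson form, and the effect of adding a point, are studied in \cite{CDE}. Proposition \ref{cores} is a case of the stratification of Kulkarni and Pinkall \cite{KP}, and section \ref{schwarzian} is in the spirit of Scannell and Wolf \cite{SW}. We have not found elsewhere the use of finite covers made in section \ref{erase}, nor the estimates of propositions \ref{stokes} and \ref{key}.

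The plan is the following.
\begin{itemize}
\item Section \ref{geom} contains the notions of projective geometry that we need.
\item In section \ref{flags}, we define the invariants of flags and the form $H$.
\item In section \ref{elem}, we study the two types of deformations which preserve the complex structure.
\item In section \ref{erase}, we erase vertices and obtain the main estimate, proposition \ref{key}.
\item Theorem \ref{kahler} is proved in section \ref{solve}.
\item Theorem \ref{darboux} is proved in section \ref{infinity}. Only this section uses \cite{BS}, \cite{SY} and the renormalized volume.
\end{itemize}

\section{Complex projective geometry}\label{geom}

\subsection{Generalities}

We refer to \cite{Du} for details, and we write $\I=\sqrt{-1}$. A projective structure $\sigma$ is given by a developing map $\dev:\St\to\CP$, which we freely compose with M\"obius transformations. A \emph{M\"obius field} is a holomorphic vector field on $\CP$, that is, a polynomial of degree at most 2.

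\begin{defi}
A \emph{disc} (resp. an \emph{open disc}) is a subset of $\St$ which $\dev$ maps homeomorphically onto a closed (resp. open) round disc.
\end{defi}

\begin{lem}\label{glue}
If two discs meet, then $\dev$ is injective on their union, and their images do not cover $\CP$.
\end{lem}

\begin{proof}
The intersection of the two images is connected. The two inverse branches of $\dev$ agree at one of its points, hence on all of it, and they define a continuous section of $\dev$. A section over $\CP$ would have open and compact image in $\St$, which is impossible.
\end{proof}

Let $\rho_0|dz|$ be the conformal metric of curvature $-1$ on $S$. The \emph{Thurston metric} $\rho_\sigma|dz|$ is, at each point, the infimum of the Poincar\'e metrics of the open discs containing that point. The infimum is attained, and $\rho_\sigma$ is of class $C^{1,1}$ with non-positive curvature \cite{KP}. The Schwarz lemma gives $\rho_0\leq\rho_\sigma$.

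For a holomorphic quadratic differential $q$, a Beltrami differential $\mu$ and a conformal metric $\rho$, we set
\begin{equation}\label{wp}
(q,\mu)=\int_Sq\mu\,dx\,dy,\qquad \|q\|^2_\rho=\int_S\frac{|q|^2}{\rho^2}\,dx\,dy,\qquad
\|\mu\|_{WP}=\max_{q\neq0}\frac{|(q,\mu)|}{\|q\|_{\rho_0}}.
\end{equation}

\subsection{Circle patterns}\label{patterns}

Let $V\subset S$ be a set of $N$ points, with preimage $\Vt\subset\St$. A disc is \emph{empty} if its interior misses $\Vt$. Its \emph{vertices} are the points of $\Vt$ on its boundary. If there are at least two, its \emph{core} is the ideal polygon, or the geodesic, which they span for the Poincar\'e metric of the disc.

\begin{defi}\label{defpattern}
A \emph{Delaunay circle pattern} with vertex set $V$ is a non-empty $\Gamma$-invariant family $\cD$ of empty discs, finite modulo $\Gamma$, such that each member has at least three vertices, and any two consecutive vertices of a member are vertices of another member.
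\end{defi}

Let $D\neq D'$ be empty discs with at least two vertices, whose interiors meet. They are not nested, so by lemma \ref{glue} we may assume that
\begin{equation}\label{normal}
D=\{0\leq\arg z\leq\pi\},\qquad D'=\{-\theta\leq\arg z\leq\pi-\theta\},\qquad 0<\theta<\pi.
\end{equation}
The vertices of each disc lie outside the interior of the other. Thus the core of $D$ lies in $\{\pi/2\leq\arg z<\pi\}$ and that of $D'$ in $\{-\theta<\arg z\leq\pi/2-\theta\}$. In particular, distinct discs have disjoint cores.

Suppose that $D,D'\in\cD$ share two vertices $i$ and $j$, which are then at $0$ and $\infty$. We call \emph{crescent} the sector $\{\pi/2-\theta<\arg z<\pi/2\}$. Its bisector is the \emph{edge} $e=ij$, and $\theta_e=\theta$ is the \emph{angle} of $e$. Each ray of the crescent is the core of an empty half-plane whose only vertices are $i$ and $j$.

\begin{prop}\label{cores}
\begin{enumerate}
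\item The cores of the members of $\cD$ and the crescents form a partition of $\St\setminus\Vt$. The edges define a cell decomposition of $S$, and the angles at each vertex add up to $2\pi$.
\item Send a vertex $i$ to $\infty$. Its neighbours are mapped to the corners of a convex polygon $\Pi_i$ with exterior angles $\theta_{ij}$. The union of the members of $\cD$ through $i$ is mapped homeomorphically onto the complement of the interior of $\Pi_i$.
\end{enumerate}
\end{prop}

\begin{proof}
The pieces are disjoint, since they are made of distinct cores. Their union is closed in $\St\setminus\Vt$ by local finiteness. It is open because each side of a polygonal core borders a crescent. Hence it is everything. The faces of the decomposition are the cores enlarged by the adjacent half-crescents. At a vertex the cores have angle zero, which gives the angle sum.

When $i=\infty$, the discs through $i$ are half-planes. Two consecutive boundary lines meet at a neighbour $j$, where by (\ref{normal}) one turns right by $\theta_{ij}$. A closed polygon which always turns right, by a total angle $2\pi$, is convex. The last assertion follows from lemma \ref{glue}.
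\end{proof}

The \emph{type} of the pattern is its cell decomposition, up to isotopy, together with the angles. We denote by $\rho_V$ the metric on $S\setminus V$ which is the Poincar\'e metric of $D$ on the core of each $D\in\cD$, and $|dz/z|$ on the crescents. At each point it is the Poincar\'e metric of some disc, so that
\begin{equation}\label{metrics}
\rho_0\leq\rho_\sigma\leq\rho_V.
\end{equation}

Let $T$ be a triangulation obtained by adding diagonals to the faces, and set $\theta_e=0$ on the diagonals. Write $z_i=\dev(i)$. If the edge $e=ij$ has the triangle $ijk$ on its left and $jil$ on its right, its cross-ratio is
$$X_e=-\frac{(z_k-z_i)(z_l-z_j)}{(z_k-z_j)(z_l-z_i)}.$$
When $z_i=0$ and $z_j=\infty$ it equals $-z_k/z_l$, and (\ref{normal}) shows that $\arg X_e=\theta_e$.

Let $\cP_N$ be the complex manifold, of dimension $6g-6+N$, of marked projective surfaces with a set of $N$ points. Near any of its points, $P(\Theta)$ is the subset of $\cP_N$ defined by
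\begin{equation}\label{equations}
\arg X_e=\theta_e\quad\text{for all edges $e$ of $T$.}
\end{equation}
Indeed, these equations keep the vertices of each face on a circle, and the corresponding discs remain empty.

\section{Invariants of flags}\label{flags}

A flag of $\C^2$ is a point of $\CP$. Thus a point of $\cP_N$ gives an equivariant family of flags $(z_i)_{i\in\Vt}$, and a tangent vector $w$ gives a first order deformation of this family. Derivatives along $w$ are denoted by dots.

\subsection{Invariants of two and three flags}

Choose vectors $\xi_i\in\C^2$ spanning the lines $z_i$, equivariant up to sign and depending holomorphically on the point of $\cP_N$.

\begin{defi}
If $z_i\neq z_j$, we let $a_{ij}(w)=a_{ji}(w)$ be the derivative of $\log\det(\xi_i,\xi_j)$ along $w$. For two symmetric functions $a,b$ of pairs, we set
$$\Omega_{ijk}(a,b)=(a_{ki}-a_{jk})\,b_{ij}+(a_{ij}-a_{ki})\,b_{jk}+(a_{jk}-a_{ij})\,b_{ki}.$$
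\end{defi}

The function $a(w)$ is $\Gamma$-invariant and $\C$-linear in $w$. Another choice of the $\xi_i$ changes $a_{ij}$ into $a_{ij}+\kappa_i+\kappa_j$. The expression $\Omega_{ijk}$ is alternating in $i,j,k$, so it extends linearly to 2-chains.

\subsection{Invariant of four flags}

\begin{prop}\label{four}
Consider four distinct flags, normalized so that $(z_0,z_1,z_2,z_3)=(\infty,\zeta,0,1)$, and the chain $\partial[0123]=[123]-[023]+[013]-[012]$. If $a=a(w)$ and $a'=a(w')$, then
$$\Omega_{\partial[0123]}(a,a')=0,\qquad
\I\,\Omega_{\partial[0123]}(a,\bar a)=\frac{2\,\Im\zeta}{|\zeta(\zeta-1)|^2}\,|\dot\zeta|^2.$$
\end{prop}

\begin{proof}
Set $A=a_{02}+a_{13}-a_{01}-a_{23}$ and $B=a_{03}+a_{12}-a_{01}-a_{23}$, seen as linear forms in $a$. Collecting the coefficients of the $b_{ij}$ gives
$$\Omega_{\partial[0123]}(a,b)=A(a)B(b)-B(a)A(b).$$
For $a=a(w)$, one has $A=\dot\zeta/(\zeta-1)$ and $B=\dot\zeta/\zeta$. Both formulas follow.
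\end{proof}

\subsection{Summary: two forms attached to a pattern}\label{summary}

Let $x_e(w)=\dot X_e/X_e=a_{ki}-a_{jk}+a_{lj}-a_{il}$. Summing $\Omega_{ijk}$ over the oriented triangles of $T$, we obtain
\begin{equation}\label{forms}
\Omega(w,w')=\sum_e x_e(w)\,a_e(w'),\qquad H(w,w')=\I\sum_e x_e(w)\,\overline{a_e(w')}.
\end{equation}
The form $\Omega$ is $\C$-bilinear and alternating, and $H$ is Hermitian. We abbreviate $H(w,w)$ to $H(w)$.

\begin{lem}\label{abel}
Keep a vertex $i$ at $\infty$ during the deformation, and let $p_1,\dots,p_m$ be the images of its neighbours in $T$, in positive cyclic order. Then
$$\sum_jx_{ij}=0,\qquad\sum_jx_{ij}\,p_j=0,\qquad\Big|\sum_jx_{ij}\,\bar p_j\Big|\leq4\pi\max_j|\dot p_j|.$$
\end{lem}

\begin{proof}
With $d_j=p_{j+1}-p_j$ we have $X_{ij}=d_{j-1}/d_j$. Hence, for any numbers $f_j$,
$$\sum_j x_{ij}f_j=\sum_j\frac{\dot d_j}{d_j}\,(f_{j+1}-f_j).$$
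This gives the two equalities. For $f_j=\bar p_j$, a second summation by parts gives $\sum_j\dot p_j(\bar d_{j-1}/d_{j-1}-\bar d_j/d_j)$. The bracket has modulus $2\sin\theta_{ij}\leq2\theta_{ij}$, and the angles add up to $2\pi$.
\end{proof}

By the first equality, $\Omega$ and $H$ do not depend on the choice of the $\xi_i$. They do not depend on the diagonals either. Indeed, a flip inside a face changes $T$ by the boundary of a tetrahedron with $\zeta$ real, and proposition \ref{four} applies.

Lam proved that the pull-back of Goldman's form to $\cP_N$ is $-\Omega$, which is half of the complexification of Penner's form \cite[Theorem 1.1]{La1}. Thus $\Omega$ is closed, and
$$\omega=-\Omega\quad\text{on }P(\Theta).$$

\section{Elementary deformations}\label{elem}

We still denote by $F$ the holomorphic map $\cP_N\to\cT$. The kernel of $dF$ is a direct sum $\cN\oplus\cQ$. The vectors of $\cN$ move the points of $V$ on a fixed projective surface. Those of $\cQ$ change the projective structure on a fixed pointed Riemann surface.

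\subsection{Moving the vertices}

For $n\in\cN$ the holonomy is constant, and $a_{ij}(n)=\alpha_{ij}+\alpha_{ji}$, where $\alpha_{ij}=\det(\dot\xi_i,\xi_j)/\det(\xi_i,\xi_j)$ is $\Gamma$-invariant. Take a coordinate $p$ in which $i=\infty$, and let $\nu_i$ be the velocity of $i$ in the coordinate $1/p$. Then $\alpha_{ij}=\kappa_i-\nu_ip_j$ for some constant $\kappa_i$. We group the terms of (\ref{forms}) by vertices and use lemma \ref{abel}. For every tangent vector $w$, this gives
\begin{equation}\label{Nnull}
\Omega(w,n)=0,\qquad H(w,n)=-\I\sum_{i\in V}\bar\nu_i\sum_jx_{ij}(w)\,\bar p_j.
\end{equation}

\subsection{Changing the Schwarzian derivative}\label{schwarzian}

A holomorphic quadratic differential $q$ defines a vector $y_q\in\cQ$. The velocity of the developing map is a holomorphic vector field $u$ on $\St$, with $u'''=q$ in projective charts.

The rule $\pm(z,1)/\sqrt v\leftrightarrow v\,\partial_z$ identifies equivariantly the non-zero vectors of $\C^2$, up to sign, with the non-zero tangent vectors of $\CP$. We take for $\xi_i$ the developed image of a fixed tangent vector at $i$. Then
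$$a_{ij}(y_q)=\frac{u(z_i)-u(z_j)}{z_i-z_j}-\frac{u'(z_i)+u'(z_j)}2,$$
and this is unchanged when a M\"obius field is subtracted from $u$.

Given a deformation $w$ and a triangle $t$, let $m_t$ be the M\"obius field which agrees with the velocities of the three vertices of $t$. Put the ends $i,j$ of an edge $e$ at $0,\infty$, with the triangle $t$ on its left and $t'$ on its right. Since $X_e=-z_k/z_l$, we have
\begin{equation}\label{jump}
m_t-m_{t'}=x_e(w)\,z\,\partial_z.
\end{equation}
For $w=y_q$, let $P_t(z)=(c_2\eta^2+c_1\eta+c_0)\,\partial_\eta$ be the M\"obius field which has the same 2-jet as $u-m_t$ at the point $z$. It satisfies
\begin{equation}\label{jet}
dP_t=\tfrac12\,q(z)(\eta-z)^2\,dz\;\partial_\eta.
\end{equation}
The field $u-m_t$ vanishes at $i$ and $j$, with derivatives $c_1(0)$ and $-c_1(\infty)$. Therefore
\begin{equation}\label{period}
2a_e(y_q)=c_1(\infty)-c_1(0)=-\int_eq(z)\,z\,dz.
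\end{equation}

\begin{lem}\label{pairing}
If $dF(w)$ is represented by $\mu$, then $\Omega(w,y_q)=\I\,(q,\mu)$.
\end{lem}

\begin{proof}
Represent $w$ by a family of developing maps, with $V$ fixed in $S$. Its velocity $f$ is a smooth vector field on $\St$, and we may take $\mu=\bar\partial f$. The fields $f-m_t$ are $\Gamma$-equivariant. By Stokes' formula, (\ref{jump}) and (\ref{period}),
$$(q,\mu)=\frac1{2\I}\sum_t\int_{\partial t}q\,(f-m_t)\,dz=-\frac1{2\I}\sum_ex_e(w)\int_eq\,z\,dz=\frac1\I\,\Omega(w,y_q).\qedhere$$
\end{proof}

\begin{prop}\label{stokes}
For every $q$, one has $\|q\|^2_{\rho_V}\leq-H(y_q)\leq2\|q\|^2_{\rho_V}$.
\end{prop}

\begin{proof}
In this proof, each triangle $t$ is realized as an ideal triangle in the core of its disc. In a chart where this disc is $\{\Re z\geq0\}$, consider the Hermitian form on M\"obius fields
$$\la P,P'\ra=c_1\bar c_1'+2c_2\bar c_0'+2c_0\bar c_2'.$$
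It is obtained from the discriminant by applying to $P'$ the reflection in the boundary circle, so it depends only on the disc. By (\ref{jet}), the differential of $\la P_t,dP_t\ra$ is $2(\Re z)^2|q|^2dz\wedge d\bar z$. Let $I_0$ be the integral of $|q|^2/\rho_V^2$ over the polygonal cores in $S$. Stokes' formula gives
\begin{equation}\label{bulk}
\sum_t\int_{\partial t}\la P_t,dP_t\ra=-4\I\,I_0.
\end{equation}

We compute the left-hand side edge by edge. Keep the notation of (\ref{jump}), and write $z=e^s$ with $s=\tau+\I\varphi$. Set $u-m_t=z\,v(s)\,\partial_z$, $h=v'$ and $Q=z^2q$. Then
$$Q=h''-h,\qquad c_2=\frac{h'+h}{2z},\qquad c_1=v-h',\qquad c_0=\frac{z(h'-h)}2.$$
The function $h$ and its derivatives decay exponentially as $\tau\to\pm\infty$. Rotate the chart so that the side of $t$ is the positive real axis. Along this side, (\ref{jet}) gives
$$\la P_t,dP_t\ra=\beta,\qquad\text{where }\beta=c_1\,d\bar c_1+h'\,\overline Q\,d\tau.$$
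The form $\beta$ is unaffected by rotations of the chart. For $t'$, the function $h$ is the same, and $c_1$ is replaced by $c_1+x_e$.

Now place the crescent at $0<\varphi<\theta_e$. By (\ref{period}), the contribution of $e$ to (\ref{bulk}) is
$$\int_{\varphi=\theta_e}\beta-\int_{\varphi=0}\beta-2x_e\bar a_e=-\iint d\beta-2x_e\bar a_e.$$
Since $dc_1=-Q\,ds$, we have
$$d\beta=-\I\,\big(2|Q|^2+h''\overline Q-h'\overline{Q'}\big)\,d\tau\wedge d\varphi.$$
Integration by parts in $\tau$ yields $-\iint d\beta=2\I\iint(|Q|^2+|h''|^2+|h'|^2)$. Summing over the edges, we get
$$-H(y_q)=2I_0+\sum_e\iint\big(|Q|^2+|h''|^2+|h'|^2\big)\,d\tau\,d\varphi.$$
On the other hand, $\|q\|^2_{\rho_V}=I_0+\sum_e\iint|Q|^2$, and $\iint|Q|^2=\iint(|h''|^2+2|h'|^2+|h|^2)$. The two inequalities follow.
\end{proof}

\section{Erasing vertices}\label{erase}

We fix a pattern with vertex set $V$, and consider patterns on finite covers of $S$ whose vertex set $W\subset\St$ is contained in $\Vt$. A tangent vector to $\cP_N$ deforms all these patterns. If the cover has degree $d$, we let $H_W$ be the Hermitian form of the pattern divided by $d$. We let $\dens(W)$ be the number of its vertices divided by $d$. Both are unchanged on passing to a further cover.

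\subsection{Erasing one vertex}

A vertex $z$ is \emph{erasable} if no disc of the pattern has two lifts of $z$ among its vertices. Since $\Gamma$ is residually finite, all vertices become erasable in a suitable finite cover.

\begin{prop}\label{monotone}
Let $z$ be an erasable vertex, and let $W'$ be obtained from $W$ by removing its lifts. Then $W'$ is the vertex set of a pattern, and $H_{W'}(w)\leq H_W(w)$ for all $w$. In case of equality, the velocities of a lift of $z$ and of all its neighbours are the values of a single M\"obius field.
\end{prop}

\begin{proof}
Send a lift, still called $z$, to $\infty$. Consider the closed Euclidean discs which contain $\Pi_z$ and have at least three of its corners on their boundary. The polygons spanned by these corners tile $\Pi_z$. This is the farthest point Delaunay subdivision, that is, the projection of the upper convex hull of the corners lifted to a paraboloid. By proposition \ref{cores}, the exteriors of these Euclidean discs lift to discs in $\St$, which we call \emph{new}. The only point of $W$ in the interior of a new disc is $z$, and its vertices are neighbours of $z$.

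Take the new discs for all the lifts of $z$, and the old discs which keep at least three vertices. We check the last condition of definition \ref{defpattern}.
\begin{itemize}
\item An inner side of the subdivision of $\Pi_z$ belongs to two new discs.
\item A side $jk$ of $\Pi_z$ belongs to a new disc and to an old disc through $z$. If the latter is discarded, it was the disc of the triangle $zjk$. The other old disc along $jk$ is then either kept, or replaced along $jk$ by a new disc of another lift.
\item Any other side is an old edge, both of whose discs are kept.
\end{itemize}
So we have a pattern with vertex set $W'$.

Choose the triangulation $T$ of the old pattern with no diagonal at $z$. The triangles at $z$ are then the $zjk$, where $jk$ is a side of $\Pi_z$. Replace them by triangles $t$ which refine the subdivision of $\Pi_z$. We obtain a triangulation $T'$ of the new pattern, and as 2-chains
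$$T'-T=\sum_t\partial[z,t].$$
Each $t$ is oriented as the boundary of a disc containing $\infty$, that is, clockwise. In the notation of proposition \ref{four} this means $\Im\zeta<0$, whence the inequality.

If equality holds, then $\dot\zeta=0$ for each $t$, so that $z$ and the vertices of $t$ move by a M\"obius field. For two adjacent triangles these fields agree at three points, hence they are equal.
\end{proof}

\subsection{Erasing almost all vertices}

We call \emph{descendant} a pattern obtained from the given one by finitely many passages to finite covers and erasures.

\begin{lem}\label{sparse}
There are descendants of arbitrarily small density.
\end{lem}

\begin{proof}
Take a descendant of density $\delta$, on a cover of degree $d$ in which all vertices are erasable. Its graph has no loop. It has $\delta d$ vertices and at most $3\delta d+6(g-1)d$ edges. By Tur\'an's theorem, there is a set $I$ of pairwise non-adjacent vertices with
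$$|I|\geq\frac{\delta^2d}{7\delta+12(g-1)}.$$
When a vertex of $I$ is erased, the new discs and the new edges involve only its neighbours. The other vertices of $I$ therefore remain erasable and pairwise non-adjacent, and we can erase them all. The density drops by at least $\delta^2/(7\delta+12(g-1))$. Under iteration it tends to $0$.
\end{proof}

\begin{lem}\label{small}
Let $n\in\cN$ and $w\in\cN\oplus\cQ$. There is a constant $C$ such that $|H_W(w,n)|\leq C\dens(W)$ for every descendant $W$.
\end{lem}

\begin{proof}
Choose a $\Gamma$-invariant family of disjoint discs $B_i$, $i\in\Vt$, with $i$ in the interior of $B_i$. At the vertex $i$, we use a coordinate $p$ in which $i=\infty$ and $B_i=\{|p|\geq1\}$. The numbers $|\nu_i|$ then take finitely many values. By (\ref{Nnull}) and lemma \ref{abel}, it is enough to bound $|\dot p_j|$ uniformly when $i$ and $j$ lie on the boundary of a common disc $D$. Here $D$ is a half-plane, and $|p_j|<1$ by lemma \ref{glue}. By linearity, there are two cases.

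Suppose that $w\in\cN$. To keep $i$ at $\infty$, we subtract a bounded multiple of $p^2\partial_p$, which is bounded at $p_j$. It remains to bound the velocity $v_j$ of $j$. By lemma \ref{glue}, the image of $B_j$ is a Euclidean disc, whose intersection with $D$ lies in the unit disc. The distance from $p_j$ to its boundary is therefore at most $1$, and its Poincar\'e density at $p_j$ is at least $1$. Hence $|v_j|$ is at most the Poincar\'e length of $v_j$ in $B_j$, and this length takes finitely many values.

Suppose that $w=y_q$. We subtract from $u$ the M\"obius field which has the same 2-jet at $i$. By (\ref{jet}),
$$\dot p_j=\frac12\int_\infty^{p_j}q(p)(p_j-p)^2\,dp.$$
We integrate along the ray of $D$ orthogonal to $\partial D$. There is a constant $C_q$ with $|q|\leq C_q\rho_0^2$. The Schwarz lemma in $D$ gives $\rho_0(p)\leq1/|p-p_j|$ on the ray, and in $B_i$ it gives $\rho_0(p)\leq2/(|p|^2-1)$ for $|p|>1$. The integral is thus bounded by a universal multiple of $C_q$.
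\end{proof}

\begin{prop}\label{key}
For all $n\in\cN$ and all $q$, one has
$$H(n+y_q)\geq-2\|q\|^2_{\rho_\sigma}.$$
Moreover, $H$ is positive definite on $\cN$.
\end{prop}

\begin{proof}
Let $W$ be a descendant. Proposition \ref{stokes}, applied on the cover, and (\ref{metrics}) give $H_W(y_q)\geq-2\|q\|^2_{\rho_\sigma}$. By proposition \ref{monotone} and lemma \ref{small},
$$H(n+y_q)\geq H_W(n+y_q)\geq-2\|q\|^2_{\rho_\sigma}-C\dens(W).$$
The inequality follows from lemma \ref{sparse}. In particular $H(n)\geq0$, and the same holds with $H_W$ in place of $H$.

Assume that $H(n)=0$. Then $H_W(n)=0$ for every descendant, and every erasure is a case of equality in proposition \ref{monotone}. So in every descendant, each vertex and its neighbours move by one M\"obius field. Let $m_i$ be this field for the vertex $i$ of the original pattern.

Let $i,j,k$ be consecutive vertices of a face. Pass to a cover in which $j$ is erasable and is not identified with any other neighbour of $i$, and erase $j$. The vertex $i$ is now adjacent to $k$. It is still adjacent to its other old neighbours, of which there are at least two. Its new M\"obius field is therefore $m_i$, so $m_i$ gives the velocity of $k$. Thus $m_i$ and $m_j$ agree at $i$, $j$ and $k$, and they are equal.

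It follows that all vertices move by the same M\"obius field. This field is invariant under the holonomy, so it induces a holomorphic vector field on $S$. As $g\geq2$ it vanishes, and $n=0$.
\end{proof}

\section{Solving the linearized equations}\label{solve}

The solutions of the linearization of (\ref{equations}) form the real vector space
$$\cR=\{w\;:\;x_e(w)\in\R\text{ for all }e\}.$$
By (\ref{forms}), we have
\begin{equation}\label{real}
H(w,w')=\I\,\overline{\Omega(w,w')}\qquad\text{for $w\in\cR$ and any $w'$.}
\end{equation}
This has three consequences. First, $H(w)=0$ on $\cR$. Second, $\Omega$ is real on $\cR$, since $H$ is Hermitian. Third, $\cR$ is $H$-orthogonal to $\cN$, by (\ref{Nnull}).

\begin{proof}[Proof of theorem \ref{kahler}]
Let $\cM$ be the $H$-orthogonal of $\cN$ in $\cN\oplus\cQ$. Since $H$ is definite on $\cN$, for each $q$ there is a unique $n\in\cN$ such that $\hat y_q=y_q+n$ belongs to $\cM$. It satisfies $H(\hat y_q)=H(y_q)-H(n)$. Propositions \ref{stokes} and \ref{key} give
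\begin{equation}\label{twosided}
\|q\|^2_{\rho_V}\leq-H(\hat y_q)\leq2\|q\|^2_{\rho_\sigma}.
\end{equation}
So $H$ is negative definite on $\cM$.

\emph{The complex structure.} A vector $w\in\cR\cap\ker dF$ lies in $\cM$ and has $H(w)=0$, so it is zero. Hence $\dim_\R\cR\leq6g-6$. The map $(\arg X_e)$ takes its values in the affine space of functions on the $6g-6+3N$ edges whose sum at each vertex is $2\pi$. These $N$ conditions are independent, because a function on vertices with $\kappa_i+\kappa_j=0$ on the three sides of a triangle vanishes on that triangle. The affine space thus has dimension $6g-6+2N$, whereas $\dim_\R\cP_N=12g-12+2N$. It follows that $\dim_\R\cR=6g-6$ and that $(\arg X_e)$ is a submersion. So $P(\Theta)$ is a submanifold with tangent space $\cR$, and $F$ is a local diffeomorphism on it.

\emph{The type of $\omega$.} For $w\in\cR$, the vector $Jw\in\cR$ is defined by $dF(Jw)=\I\,dF(w)$. The vector $w^\sharp=\I w-Jw$ lies in $\ker dF$ and is $H$-orthogonal to $\cN$, so $w^\sharp\in\cM$. By (\ref{Nnull}) and lemma \ref{pairing}, $\Omega$ vanishes on $\ker dF$. The real part of the relation $\Omega(w_1^\sharp,w_2^\sharp)=0$ reads $\omega(Jw_1,Jw_2)=\omega(w_1,w_2)$.

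\emph{Positivity.} Let $\mu$ represent $dF(w)$. Using (\ref{real}), (\ref{Nnull}) and lemma \ref{pairing}, we find
$$H(w^\sharp)=2\,\Omega(w,Jw)=-2\,\omega(w,Jw),\qquad H(w^\sharp,\hat y_q)=2\I\,\overline{(q,\mu)}.$$
We apply the Cauchy--Schwarz inequality for $-H$ on $\cM$, and then (\ref{twosided}):
\begin{equation}\label{precise}
\omega(w,Jw)=\max_{q\neq0}\frac{2\,|(q,\mu)|^2}{-H(\hat y_q)}\geq\max_{q\neq0}\frac{|(q,\mu)|^2}{\|q\|^2_{\rho_\sigma}}.
\end{equation}
Since $\rho_\sigma\geq\rho_0$, the right-hand side is at least $\|\mu\|^2_{WP}$. The form $\omega$ is closed, $J$-invariant and positive, so it is a K\"ahler form.
\end{proof}

\begin{rem}
The space $\I\cR$ consists of the deformations which preserve the numbers $|X_e|$, that is, the cusped hyperbolic metric of the associated ideal polyhedral surface. This is the dual problem studied by Lam and Lutz \cite{LL}. As $\Omega$ is $\C$-bilinear, it is also real and non-degenerate on $\I\cR$.
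\end{rem}

\section{Controlling the metric at infinity}\label{infinity}

From now on, $C$ denotes a constant which does not depend on the point of $P(\Theta)$. We use the following known results.
\begin{itemize}
\item[(A)] The map $F:P(\Theta)\to\cT$ is proper \cite{SY}.
\item[(B)] The space $P(\Theta)$ contains exactly one Fuchsian structure (\cite[Theorem 4]{BS}; see \cite{SY} for the fact that its hypotheses hold whenever $P(\Theta)\neq\emptyset$).
\item[(C)] Let $f:\cT\to\R_{>0}$ be the sum of the hyperbolic lengths of a finite filling system of simple closed curves. Then $f$ is proper, its only critical point is a non-degenerate minimum, and $\log f$ is strictly plurisubharmonic \cite{Ke,Wo2}.
\end{itemize}
We also write $f$ for $f\circ F$.

\subsection{An exhaustion function}

The structure $\sigma$ bounds a hyperbolic end, whose inner boundary is pleated along a measured lamination of length $\ell_\sigma$. The area of $\rho_\sigma$ is $\cA=4\pi(g-1)+\ell_\sigma$, see \cite{Du}.

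\begin{lem}\label{lengths}
One has $f\leq C\cA$ on $P(\Theta)$.
\end{lem}

\begin{proof}
Each curve of the system is homotopic to a fixed edge path, and $\rho_0\leq\rho_\sigma$. So it suffices to show that the ends $i,j$ of an edge $e$ are at $\rho_\sigma$-distance at most $4+2\cA/\theta_e$ in $\St$.

Write the Thurston metric on the crescent as $m\,|dz/z|$. The crescent embeds in $S$, so one of its rays satisfies $\int m^2d\tau\leq\cA/\theta_e$, where $\tau=\log|z|$. Let $x$ be a point of this ray with $m(x)\leq1/2$. Send $x$ to $\infty$ and $i,j$ to $-1,1$. The ray becomes the union of the half-lines $(-\infty,-1]$ and $[1,+\infty)$. The open disc $\Delta$ which realizes $\rho_\sigma$ at $x$ becomes the complement of a Euclidean disc of radius $m(x)$. One of the two half-lines stays at distance at least $1$ from the centre of that Euclidean disc. It therefore lies in $\Delta$, within Poincar\'e distance $\log3$ of $x$. Hence $x$ is at $\rho_\sigma$-distance less than $2$ from $i$ or from $j$.

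Outside the two balls of radius $2$ about $i$ and $j$, we thus have $m>1/2$ on the ray. This part of the ray has length at most $2\int m^2d\tau$, and the claim follows.
\end{proof}

We now recall some facts about the renormalized volume. Let $\rho$ be a conformal metric, and let $S_r(\rho)$ be the Epstein surface of $e^r\rho$, for $r$ large. Let $V_r$ be the volume between the pleated boundary and $S_r(\rho)$, and let $M_r$ be the integral over $S_r(\rho)$ of the sum of the principal curvatures. The number
$$W(\rho)=V_r-\tfrac14M_r-2\pi(g-1)r$$
does not depend on $r$. Let $q_\sigma$ be the Schwarzian derivative of $\sigma$ with respect to the Fuchsian structure on the same Riemann surface.
\begin{itemize}
\item[(D)] (Schl\"afli formula \cite{Mi,So}.) The first variation of the volume of a compact hyperbolic 3-manifold with piecewise smooth boundary is a sum of terms attached to the boundary components. A polyhedral component contributes $-\frac12\sum l\,\dot\alpha$, where $l$ and $\alpha$ are the lengths and the interior dihedral angles of the edges. The same formula holds for convex polyhedra with ideal vertices, the lengths being measured up to horospheres.
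\item[(E)] (\cite{KS1,KS2}.) The term attached to $S_r(\rho_0)$, added to the variation of $-M_r/4$, equals $c\,\Re(q_\sigma,\mu)$. Here $\mu$ is the variation of the complex structure and $c\neq0$ is a universal constant.
\item[(F)] (\cite{Sc1}, \cite[\S3]{BBB}.) Write $\rho_\sigma=e^\psi\rho_0$, and let $k_0,k_\sigma$ be the curvature measures of the two metrics. Then
$$W(\rho_\sigma)=-\frac{\ell_\sigma}4,\qquad W(\rho_\sigma)-W(\rho_0)=-\frac14\int_S\psi\,(dk_0+dk_\sigma).$$
\end{itemize}
The computations behind (E) and (F) take place inside one end, so they apply to any projective structure.

\begin{prop}\label{exhaust}
There is a smooth function $\cW$ on $P(\Theta)$ such that
$$\cW\geq\cA/4,\qquad d\cW(w)=-c\,\Re\big(q_\sigma,dF(w)\big),\qquad|d\cW|^2\leq C\,\cW,$$
where the norm is that of the K\"ahler metric.
\end{prop}

\begin{proof}
The pattern defines an ideal polyhedral surface $\Sigma$ embedded in the end, with exterior dihedral angles $\theta_e$ \cite[\S3]{SY}. Let $R$ be the region between the pleated boundary and $\Sigma$. It has finite volume, and we set
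$$\cW=\Vol(R)-W(\rho_0)+\pi(g-1).$$
In (F), one has $\psi\geq0$ and the curvatures are non-positive. Thus $W(\rho_0)\leq-\ell_\sigma/4$, which gives $\cW\geq\cA/4$.

To compute $d\cW$, cut off each cusp of $R$ by a plane which varies smoothly with the pattern. This removes finitely many pyramids with an ideal apex, and leaves a compact polyhedral surface. For $r$ large, let $K$ be the compact manifold between this surface and $S_r(\rho_0)$. Then $V_r-\Vol(R)$ is the volume of $K$ minus that of the pyramids. In particular $\cW$ is smooth. We apply (D). Along the edges of $\Sigma$ the angles are constant. Along an edge of a cut, the angle of $K$ exceeds that of the pyramid by $\pi$, so the two contributions cancel. Only the term of $S_r(\rho_0)$ remains, and (E) gives the formula for $d\cW$.

The uniformizing map of $\St$ is univalent on every open disc. The Kraus--Nehari inequality therefore gives $|q_\sigma|\leq\frac32\rho_\sigma^2$, so that $\|q_\sigma\|^2_{\rho_\sigma}\leq\frac94\cA\leq9\cW$. The last inequality now follows from (\ref{precise}).
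\end{proof}

By lemma \ref{lengths} we have $f\leq C\cW$. With (A) and (C), this shows that $\cW$ is proper. The function $\sqrt{\cW}$ is proper and Lipschitz, so \emph{the metric is complete}.

The function $\cW$ has a minimum on each component of $P(\Theta)$. At such a point $q_\sigma=0$, so $P(\Theta)$ is connected by (B). The map $F$ is a proper local diffeomorphism to a simply connected manifold, and we may use it to identify $P(\Theta)$ with $\cT$.

\subsection{The symplectic type}

We write $d^cf=-df\circ J$, and $\simeq$ for ``is symplectomorphic to''. We use one more known result.
\begin{itemize}
\item[(G)] (\cite{EG}, \cite[Chapters 11--12]{CE}.) Let $f$ be a strictly plurisubharmonic exhaustion of a complex manifold, whose only critical point is a non-degenerate minimum. If its gradient for the K\"ahler form $dd^cf$ is complete, then $dd^cf$ is symplectomorphic to the standard form of a vector space.
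\end{itemize}
The argument below is a variant of the one by which Eliashberg and Gromov \cite{EG} compare two plurisubharmonic exhaustions.

\begin{proof}[End of the proof of theorem \ref{darboux}]
Let $\beta_t=\beta_0+t\,d\alpha$, $0\leq t\leq1$, be K\"ahler forms, with norms $|\cdot|_t$ and gradients $\nabla_t$. Define $Y_t$ by $\beta_t(Y_t,\cdot)=-\alpha$. By Moser's argument, $\beta_0\simeq\beta_1$ provided that each trajectory of $Y_t$, forward or backward, stays in a compact set.

We shall use two inequalities. If a K\"ahler form is at least $\kappa\,df\wedge d^cf$ with $\kappa>0$, then $|df|^2\leq1/\kappa$ for its metric. By (C), we have $dd^cf\geq f^{-1}df\wedge d^cf$.

\emph{Step 1: $\omega\simeq\omega+dd^cf$.} Take $\beta_t=\omega+t\,dd^cf$. Then $Y_t=-\nabla_tf$ and $|Y_t|_t^2\leq f/t$. Since $\beta_t\geq\omega$, proposition \ref{exhaust} gives
$$|d\cW(Y_t)|\leq C\sqrt{\cW}\sqrt{f/t}\leq C\,\cW/\sqrt t.$$
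As $t^{-1/2}$ is integrable, the proper function $\cW$ is bounded along each trajectory.

\emph{Step 2: if $\beta$ is $\omega$ or $0$, and $\chi$ is smooth and convex with $\chi'\geq1$, then $\beta+dd^cf\simeq\beta+dd^c\chi(f)$.} Set $\chi_t(s)=(1-t)s+t\chi(s)$ and $b_t(s)=s\chi_t'(s)\geq s$. Take $\beta_t=\beta+dd^c\chi_t(f)$. Then
$$Y_t=-(\chi'(f)-1)\nabla_tf,\qquad\beta_t\geq\frac{b_t'(f)}f\,df\wedge d^cf.$$
Along a trajectory $f$ does not increase, and
$$\frac d{dt}\,b_t(f)=(\chi'(f)-1)\big(f-b_t'(f)\,|df|_t^2\big)\geq0.$$
The first fact bounds $f$ in forward time, and the second bounds it in backward time.

\emph{Step 3: $\omega+dd^c\chi(f)\simeq dd^c\chi(f)$ for a suitable $\chi$.} Since $\cT$ is contractible, $\omega=d\alpha$. Choose $\chi$ as in step 2, with $\chi'(f)\geq|df|\,|\alpha|$ for the metric of $dd^cf$. This is possible because $f$ is proper. Take $\beta_t=dd^c\chi(f)+t\omega$. Then $\beta_t\geq\chi'(f)\,dd^cf$, so that $|df(Y_t)|\leq1$.

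The three steps give
$$\omega\simeq\omega+dd^cf\simeq\omega+dd^c\chi(f)\simeq dd^c\chi(f)\simeq dd^cf.$$
For the last form one has $|df|^2\leq f$, so the gradient of $f$ is complete. By (G), $(P(\Theta),\omega)$ is symplectomorphic to the standard $\R^{6g-6}$.

Finally, by Wolpert's formula \cite{Wo1}, the Fenchel--Nielsen coordinates identify $\cT$ with its Weil--Petersson form to a product of $3g-3$ half-planes of infinite area. Each of them is symplectomorphic to $\R^2$, which proves the last assertion.
\end{proof}

\end{document}
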